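# Multi-bubble blowup with arbitrary power rates for the energy supercritical NLS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the focusing nonlinear Schrödinger equation in any dimension $d\ge 11$, with any real exponent $p$ above the Joseph–Lundgren exponent. We construct finite energy solutions that blow up by concentrating the ground state at any finite set of points. Each bubble has its own prescribed phase and its own prescribed scale $\kappa_jt^{\gamma_j}$, where $\gamma_j>1/2$ is any real number. If all the rates are quantized, the solution belongs to $H^\infty$. Previously, $K$ bubbles were known only for odd $p$, with one common quantized rate, in dimensions greater than $48K+22$.

## 1. Introduction

We study
$$P(u):=i\partial_tu+\Delta u+F(u)=0,\qquad F(z)=|z|^{p-1}z,\qquad x\in\mathbb R^d,\tag{1.1}$$
where
$$d\ge11,\qquad p>p_{JL}=1+\frac{4}{d-4-2\sqrt{d-1}}.$$
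Blowup will occur as $t\downarrow0$; complex conjugation reverses time. Put
$$m=\frac2{p-1},\qquad s_c=\frac d2-m,\qquad R(x)=c|x|^{-m},\qquad c^{p-1}=m(d-2-m).$$
The function $R$ is the singular stationary solution. Let $\alpha<\beta$ be the roots of $z^2-(d-2-2m)z+2(d-2-m)$. Since $p>p_{JL}$,
$$(\beta-\alpha)^2=(d-2)^2-4pc^{p-1}>0,\qquad \alpha>2,\qquad s_c=1+\tfrac{\alpha+\beta}2>3.\tag{1.2}$$

Let $Q$ be the radial solution of $\Delta Q+Q^p=0$ with $Q(0)=1$, and let $Q_\mu=\mu^{-m}Q(\cdot/\mu)$. We use the following classical facts [GNW, YL, KS]. With $r=|x|$, there is $b>0$ such that
$$0<Q<R,\qquad Q=R-br^{-m-\alpha}+o(r^{-m-\alpha})\quad(r\to\infty).$$
The function $w=Q/R-1$ solves
$$(r\partial_r+\alpha)(r\partial_r+\beta)w=-c^{p-1}\big((1+w)^p-1-pw\big)=O(w^2).$$
Variation of constants therefore gives, with all derivatives,
$$Q=R-br^{-m-\alpha}+O(r^{-m-a})\qquad\text{for }r\ge1\text{ and every }a<\min(2\alpha,\beta).\tag{1.3}$$

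### Previous results

The following results on concentration of $Q_{\mu(t)}$ are, to our knowledge, the best available. All of them assume that $p$ is an odd integer.

* Merle, Raphaël and Rodnianski [MRR] constructed one radial bubble with the *quantized* rates $\mu\sim\kappa t^{\ell/\alpha}$, for integers $\ell>\alpha/2$. They assume $\beta-\alpha>2$ and nonresonance conditions.
* X. Li [L1] constructed one radial bubble with $\mu=t^{1/2+\nu}$ for every $\nu>(\lfloor d/2\rfloor+1-s_c)/(2\alpha)$, under nonresonance conditions.
* X. Li [L2] constructed $K\ge2$ bubbles at prescribed points, all with the same phase and the same quantized scale $t^{\ell/\alpha}$. That theorem requires $\beta-\alpha\notin\mathbb Q$ and $d>\frac{2\ell}{\ell-1}(24K+11)$, so $d\ge119$ even for two bubbles. The solution is obtained in $\dot H^1\cap\dot H^M$ for some $M\le d$.

In [L1, L2] our exponent $p$ is written $2p+1$, and $\alpha,\beta$ are written $|\lambda_+|,|\lambda_-|$.

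### The new result

Fix $K\ge1$, a set $X=\{x_1,\dots,x_K\}$ of distinct points, and arbitrary numbers $\gamma_j>\frac12$, $\kappa_j>0$, $\varphi_j\in\mathbb R$. Put
$$\mu_j(t)=\kappa_jt^{\gamma_j},\qquad \nu_j=\gamma_j-\tfrac12,\qquad Q_j(t,x)=e^{i\varphi_j}Q_{\mu_j(t)}(x-x_j).$$
Call $j$ *quantized* if $\alpha\gamma_j$ is an integer. If every $j$ is quantized, put $S=\infty$. Otherwise fix any $S$ with
$$s_c<S<s_c+2\alpha\min\{\nu_j: j\text{ not quantized}\}.$$
Finally, fix $\omega\in(0,2]$ with $\omega<\beta-\alpha$.

**Theorem 1.1.** *Let $d\ge11$ and let $p>p_{JL}$ be real. There are $T>0$ and a solution $u\in C^\infty((0,T]\times\mathbb R^d)$ of (1.1), with $u\in C((0,T];H^s)$ for all $0\le s<S$, that has the following properties as $t\downarrow0$.*

1. *Near $x_j$ we have $|u-Q_j|\lesssim(t+|x-x_j|^2)^{\omega\nu_j}|Q_j|$. Outside any neighbourhood of $X$, $u$ is uniformly bounded.*
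2. *There is $u^*$ such that $u(t)\to u^*$ in $H^s$ for all $0\le s<s_c$.*
3. *With $c_*=c\,2^{s_c}\,\Gamma(\frac{d-m}2)/\Gamma(\frac m2)$,*
$$\|u(t)\|_{\dot H^{s_c}}=c_*\Big(|\mathbb S^{d-1}|\,|\log t|\sum_j\gamma_j\Big)^{1/2}+O(1).$$
4. *For $s_c<s<S$, the radiation $\zeta=u-\sum_jQ_j$ satisfies*
$$\|\zeta(t)\|_{\dot H^s}\lesssim1+\sum_jt^{\omega\nu_j-\gamma_j(s-s_c)}.$$
*If also $s<s_c+\omega\min_j(\nu_j/\gamma_j)$, then $\zeta(t)\to u^*-\sum_je^{i\varphi_j}R(\cdot-x_j)$ in $\dot H^s$.*

*Moreover, $u^*$ can be any function that is admissible in the sense of Definition 6.1. In particular, for odd $p$ it can agree with any given test function outside an arbitrarily small neighbourhood of $X$.*

The theorem of [L2] is contained in the case of equal quantized rates, with $\omega=2$. The improvements are these.

* Any number of bubbles occurs in the whole range $d\ge11$, $p>p_{JL}$, with no arithmetic condition.
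* The rates are independent and cover every type II power $\gamma_j>\frac12$. The constants $\kappa_j$ and the phases are also arbitrary.
* For quantized rates the solution is in $H^\infty$.
* Even for $K=1$, the theorem adds the exponents $p$ that are not odd integers, the resonant exponents, and the small values of $\nu$ not covered by [L1].

We make no claim about $p\le p_{JL}$ or about stability. When $\beta-\alpha\le2$, the range of convergence in (4) can be smaller than the one stated for a single bubble in [L1].

**Corollary 1.2.** *Let $p>p_{JL}$ be odd and $0\le s<s_c$. Fix $X$ and quantized rates. The $H^\infty$ data whose solutions blow up in finite time with these $K$ bubbles are dense in $H^s$.*

### Method

Section 2 shows that a localized Hardy inequality gives an energy estimate with polynomial loss, for every $K$. It then suffices to solve (1.1) up to an error $O(t^\infty)$.

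We do this by alternately inverting the elliptic operator linearized at $Q$ and the evolution operator linearized at $R$. We work in weighted spaces with generic weights, so resonances play no role.

A non-quantized bubble emits a wave with phase $|x-x_j|^2/4t$. A radial wave would hit the other bubbles and interact with their waves. The main new observation is that only the angular mean of this wave is tied to the rate. We can therefore confine each wave to a narrow cone, and choose the cones disjoint.

Several ideas come from earlier work.

* Prescribing the rate and matching several regions is due to [KST, Pe], and to [L1, L2] for this equation.
* Iterating model problems in weighted spaces is the method of geometric singular analysis. Kadar [Ka] uses it for multi-soliton blowup of the critical wave equation.
* Periodic profiles come from nonlinear geometric optics [JMR].
* The compactness argument goes back to Merle [Me].
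* Treating a nonsmooth $F$ through nowhere vanishing solutions follows Cazenave and Naumkin [CN].

**Notation.** We put $n=\frac{d+1}2$, $D(x)=\min(1,\operatorname{dist}(x,X))$ and $\langle f,g\rangle=\operatorname{Re}\int f\bar g$. The real derivative $F'(z)$ is a symmetric map of $\mathbb C=\mathbb R^2$, of norm $p|z|^{p-1}$. We fix a smooth cutoff $0\le\chi\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\tilde\chi=1-\chi$. The symbol $O(t^\infty)$ means $O(t^N)$ for every $N$.

## 2. From approximate to exact solutions

**Lemma 2.1.** *Let $V(t,x)$ be a smooth field of symmetric real-linear maps of $\mathbb C$ such that*
$$|V|\le\vartheta\tfrac{(d-2)^2}4D^{-2}+C,\qquad|\partial_tV|\le M(t)D^{-2},\qquad\vartheta<1.\tag{2.1}$$
*For $C'$ large, $E(g)=\|\nabla g\|_2^2-\langle Vg,g\rangle+C'\|g\|_2^2$ is equivalent to $\|g\|_{H^1}^2$. If $g$ is $C^1$ in time with values in the Schwartz space, and $G=(i\partial_t+\Delta+V)g\in H^1$, then*
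$$\big|\tfrac d{dt}E(g)\big|\lesssim(1+M(t))E(g)+E(g)^{1/2}\|G\|_{H^1}.$$
*The constants depend only on $d,X,\vartheta,C$.*

*Proof.* Take a smooth partition $\sum_{j=0}^K\psi_j^2=1$, where $\psi_0$ vanishes near $X$ and $\psi_j$ is supported near $x_j$ for $j\ge1$. Then
$$\sum_j\|\nabla(\psi_jg)\|_2^2=\|\nabla g\|_2^2+O(\|g\|_2^2).$$
Hardy's inequality for each $\psi_jg$ gives
$$\tfrac{(d-2)^2}4\|g/D\|_2^2\le\|\nabla g\|_2^2+O(\|g\|_2^2).$$
This proves the equivalence. Direct differentiation gives
$$\tfrac d{dt}E(g)=2\langle(\Delta+V)g,iG\rangle-\langle(\partial_tV)g,g\rangle+2C'\langle g,iVg-iG\rangle.$$
Integrate by parts in the first term and use Hardy's inequality again. ∎

**Proposition 2.2.** *Let $\Psi$ be smooth on $(0,T_0]\times\mathbb R^d$, with $T_0\le1$. Assume:*

* **(H1)** *$|\nabla^k\Psi|\le C_kt^{-C_k}\langle x\rangle^{-n+(k-2)_+}$ for all $k$. If $p$ is not an odd integer, also $|\Psi|\ge c_0\langle x\rangle^{-n}$ with $c_0>0$.*
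* **(H2)** *$V=F'(\Psi)$ satisfies (2.1) with $M(t)=C/t$.*
* **(H3)** *Every Schwartz seminorm of $P(\Psi)(t)$ is $O(t^\infty)$.*

*Then (1.1) has a smooth solution $\Psi+f$ on some interval $(0,T]$, such that every Schwartz seminorm of $f(t)$ is $O(t^\infty)$.*

*Proof.* The equation for $f$ is
$$(i\partial_t+\Delta+V)f=-P(\Psi)-\mathcal N(f),\qquad \mathcal N(f)=\int_0^1(1-\xi)F''(\Psi+\xi f)[f,f]\,d\xi.\tag{2.2}$$
We use the norms
$$\|f\|_{(k)}=\sum_{|I|+|J|\le k}\|x^I\partial^Jf\|_{H^1}\ \approx\sum_{j\le k,\ j+l\le k+1}\|\langle x\rangle^j\nabla^lf\|_2 .$$
The group $e^{it\Delta}$ is strongly continuous on the corresponding spaces. Put $k_0=4d$. We work in the open set where $\sup\langle x\rangle^n|f|<c_0/2$, taking $c_0=1$ for odd $p$.

*Nonlinear estimate.* We claim that for $k\ge k_0$ and bounded $\|f\|_{(k-1)}$,
$$\|\mathcal N(f)\|_{(k)}\lesssim t^{-C_k}\|f\|_{(k-1)}\|f\|_{(k)}.\tag{2.3}$$
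By (H1), $|F^{(l)}(\Psi+\xi f)|\lesssim t^{-C}\langle x\rangle^{n(l-1)}$. After differentiating $\mathcal N(f)$, each term consists of some $F^{(l)}$ applied to $l$ factors. Each factor is a derivative of $f$ or of $\Psi$, and at least two come from $f$.

Put the $f$-factor with the most derivatives in $L^2$. Each of the other $l-1$ factors absorbs one weight $\langle x\rangle^n$, as follows.

* An $f$-factor has $j\le\frac{k+1}2$ derivatives, and $\|\langle x\rangle^n\nabla^jf\|_\infty\lesssim\|f\|_{(k-1)}$ by Sobolev embedding.
* A factor $\nabla^j\Psi$ leaves a weight $t^{-C}\langle x\rangle^{(j-2)_+}$. We put it on the $L^2$ factor, which carries $j$ fewer derivatives.

This proves (2.3).

The same calculation shows that $f\mapsto F(\Psi+f)-F(\Psi)$ is locally Lipschitz for $\|\cdot\|_{(k)}$, locally uniformly in $t>0$. It is continuous in $t$ by dominated convergence. Hence, for each small $t_0>0$, equation (2.2) has a local solution with $f(t_0)=0$. By (2.3) and induction on $k$, this solution continues, with values in the Schwartz space, as long as $\|f\|_{(k_0)}$ stays small.

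*Energy estimate.* Let $\mathcal E_k^2=\sum_{|I|+|J|\le k}E(x^I\partial^Jf)$ and $\mathcal E_{-1}=0$. The commutator of $\Delta$ with $x^I\partial^J$ contributes $O(\|f\|_{(k)})$ in $H^1$. Since $|\nabla^jV|\lesssim t^{-C_j}\langle x\rangle^{(j-2)_+}$, the commutator with $V$ contributes $O(t^{-C_k}\|f\|_{(k-1)})$. Lemma 2.1 gives
$$\mathcal E_k'\le C_k\Big(t^{-1}\mathcal E_k+t^{-C_k}\mathcal E_{k-1}+\|P(\Psi)\|_{(k)}+\|\mathcal N(f)\|_{(k)}\Big).\tag{2.4}$$
We use the following elementary fact. If $\mathcal E(t_0)=0$ and $\mathcal E'\le Ct^{-1}\mathcal E+Bt^N$ with $N\ge C$, then $\mathcal E\le Bt^{N+1}$ for $t\ge t_0$.

Suppose $\mathcal E_{k_0}\lesssim t^N$ on $[t_0,t_1]$, with $N$ large. By (2.3), the last two terms in (2.4) are $O(t^{2N-C})$ for $k\le k_0$. Applying (2.4) successively for $k=0,\dots,k_0$ gives
$$\mathcal E_{k_0}\lesssim t^{2N-C_*}.$$
Here $C_*$ does not depend on $N$, and no constant depends on $t_0$ or $t_1$.

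Fix a large $N>C_*$, and then a small $T$ independent of $t_0$. By continuity, $f$ exists on $[t_0,T]$ and satisfies $\mathcal E_{k_0}\le t^N$. Iterating $N\mapsto2N-C_*$ gives $\mathcal E_{k_0}=O(t^\infty)$.

If $k>k_0$ and $\mathcal E_{k-1}=O(t^\infty)$, then (2.3) gives $\|\mathcal N(f)\|_{(k)}\lesssim\mathcal E_k$. Then (2.4) gives $\mathcal E_k=O(t^\infty)$ on the same interval. All these bounds are uniform in $t_0$.

Bounded subsets of the Schwartz space are relatively compact, and (2.2) bounds $\partial_tf$ on compact time intervals. By Arzelà–Ascoli, a subsequence converges as $t_0\to0$ to the required solution. Smoothness in $t$ follows from the equation. ∎

## 3. Two elliptic lemmas

Let $L_R=\Delta+F'(R)$. It acts as $\Delta+pc^{p-1}r^{-2}$ on real parts and as $\Delta+c^{p-1}r^{-2}$ on imaginary parts.

Let $\mathcal I_l$ be its set of indicial roots on spherical harmonics of degree $l$. These are the solutions $\eta$ of
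$$\eta(\eta+d-2)+v=l(l+d-2),\qquad v\in\{c^{p-1},pc^{p-1}\}.$$
They are real, and $\mathcal I=\bigcup_l\mathcal I_l$ is locally finite. We have
$$\sigma(d-2-\sigma)-pc^{p-1}=(\sigma-m-\alpha)(m+\beta-\sigma),\tag{3.1}$$
and $\mathcal I_0=\{-m-\alpha-\beta,\,-m-\beta,\,-m-\alpha,\,-m\}$.

At $\eta=-m$, the left side of the indicial equation is at most $2(d-2-m)<2d$. By (3.1) and convexity,
$$\mathcal I\cap(-m-\beta,-m-\alpha)=\emptyset,\qquad \mathcal I_l\cap(-m-\beta,-m]=\emptyset\quad(l\ge2).\tag{3.2}$$
The midpoint of the first interval is $-\frac{d-2}2$.

Write $f\in\mathrm{Sym}^\eta$ if $|\nabla^kf|\lesssim r^{\eta-k}$ on $\mathbb R^d\setminus\{0\}$ for all $k$. The next lemma is a simple case of the theory in [Ko].

**Lemma 3.1.**

*(a) If $\eta\notin\mathcal I$, then $L_R:\mathrm{Sym}^\eta\to\mathrm{Sym}^{\eta-2}$ is an isomorphism.*

*(b) Let $\eta<\eta'$. Suppose that $f\in\mathrm{Sym}^\eta$ and $L_Rf\in\mathrm{Sym}^{\eta'-2}$ on $r\le1$. If $[\eta,\eta']\cap\mathcal I_l=\emptyset$ for every degree $l$ present in $f$, then $f\in\mathrm{Sym}^{\eta'}$ on $r\le1$, with corresponding bounds.*

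*Proof.* On each harmonic of the real or imaginary part, $r^2L_R$ is a product of two factors $r\partial_r-\eta_0$ with $\eta_0\in\mathcal I_l$. Such a factor is invertible on $r^\eta L^\infty(0,\infty)$, and its inverse has norm at most $|\eta-\eta_0|^{-1}$. The inverse integrates from $0$ if $\eta>\eta_0$, and from $\infty$ if $\eta<\eta_0$.

These bounds are uniform in $l$, and the inverses commute with $r\partial_r$. The harmonic coefficients of a symbol decay faster than any power of $l$, so we can sum over harmonics. This proves (a).

For (b), cut $f$ off to $r\le1$. On the harmonics present in $f$, the inverses for $\eta$ and $\eta'$ are given by the same integrals. ∎

**Lemma 3.2.** *Let $m+\alpha<\sigma<m+\beta$. Then $\Delta+F'(Q)$ has a continuous real-linear right inverse from $\{g:|\nabla^kg|\lesssim\langle r\rangle^{-\sigma-2-k}\ \forall k\}$ to $\{f:|\nabla^kf|\lesssim\langle r\rangle^{-\sigma-k}\ \forall k\}$.*

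*Proof.* We have $(-\Delta)^{-1}r^{-\sigma-2}=r^{-\sigma}/(\sigma(d-2-\sigma))$ and $|F'(Q)|\le pc^{p-1}r^{-2}$. By (3.1), the map $f\mapsto(-\Delta)^{-1}(F'(Q)f-g)$ is a contraction on $r^{-\sigma}L^\infty$. Its fixed point solves the equation in distributions on $\mathbb R^d$. Interior elliptic estimates, on a ball and on dyadic annuli, give the stated bounds. ∎

## 4. The flow linearized at $R$

In Sections 4 and 5 we treat one bubble at the origin. Fix $\gamma>\frac12$ and a closed cone $\mathcal C$ with vertex $0$ and nonempty interior. Put
$$\mu=t^\gamma,\qquad\nu=\gamma-\tfrac12,\qquad\ell=\alpha\gamma>1,\qquad q=s_c+2\alpha\nu>3,$$
$$y=r/\sqrt t,\qquad h=t+r^2,\qquad\tau=t/h,\qquad r_\mu=\mu+r,\qquad\mathcal L_R=i\partial_t+L_R.$$
For $h\le1$ we have $h^\gamma\lesssim r_\mu\lesssim h^{1/2}$.

### Function classes

A *profile* is a smooth function $f(t,x,\theta)$ that is $2\pi$-periodic in $\theta$. It *represents* the function $f(t,x,r^2/4t)$. We write $f=\mathcal O(w)$ if
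$$|(t\partial_t)^j\,r^k\nabla_x^k\,\partial_\theta^lf|\lesssim w\qquad\text{for all }j,k,l.$$

Let $\mathcal A_q^{A,\sigma}$ be the class of functions on $\{t>0,\ x\ne0\}$ represented by a profile such that
$$f=\mathcal O(h^Ar^{-\sigma}),\qquad\partial_\theta f=\mathcal O(h^Ar^{-\sigma}\tau^q),\qquad\operatorname{supp}\partial_\theta f\subset\{x\in\mathcal C,\ y\ge1\}.\tag{4.1}$$
Let $\mathcal B_q^{A,\sigma}$ be the analogous class on $\{t>0,\ h<h_0\}$, including $x=0$. In its definition $r$ is replaced by $r_\mu$, both in the weight and in the meaning of $\mathcal O$.

**If $\ell$ is an integer, all profiles are required to be independent of $\theta$.** Every step below preserves this requirement. Products and compositions with $F$ are computed on profiles. They preserve the support condition and the factor $\tau^q$.

### Borel summation

Each class we use is defined by countably many bounds containing a factor $\lambda^B$. Here $\lambda$ is a bounded weight, namely $\tau$, $h$ or $t\langle x\rangle^{-1/2}$, and we call $B$ the order.

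The cutoffs $\chi(\lambda/\delta)$ act boundedly on these classes, uniformly in $\delta$. If $f$ has order $B$, then $\chi(\lambda/\delta)f\to0$ in each class of lower order as $\delta\to0$, while $\tilde\chi(\lambda/\delta)f$ has every order.

Consequently, if $f_i$ has order $B_i$, where $B_i$ increases strictly to $\infty$, then $\sum_i\chi(\lambda/\delta_i)f_i$ converges for sufficiently small $\delta_i$. Its tail from index $I$ has order $B_I$. Each $\delta_i$ can be chosen before $f_{i+1}$ is known.

### Oscillatory terms

With $\theta=r^2/4t$,
$$(i\partial_t+\Delta)(e^{ik\theta}f_k)=e^{ik\theta}\Big[(k-k^2)\frac{r^2}{4t^2}+\frac it\Big(t\partial_t+k\big(r\partial_r+\tfrac d2\big)\Big)+\Delta\Big]f_k.\tag{4.2}$$
For a profile $g=\sum g_ke^{ik\theta}$, define $\mathcal Kg=\sum f_ke^{ik\theta}$ by
$$f_0=-i\int_0^tg_0(t',x)\,dt',\qquad f_1=-it\int_0^1\xi^{d/2}g_1(\xi t,\xi x)\,d\xi,\qquad f_k=\frac{4t^2g_k}{(k-k^2)r^2}\quad(k\ne0,1).\tag{4.3}$$
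In $f_1$ we may replace $\int_0^1$ by $-\int_1^\infty$. Whenever the integrals and their derivatives converge absolutely,
$$(i\partial_t+\Delta)\mathcal Kg-g=\sum_ke^{ik\theta}\Delta f_k+\frac it\sum_{k\ne0,1}e^{ik\theta}\Big(t\partial_t+k\big(r\partial_r+\tfrac d2\big)\Big)f_k.\tag{4.4}$$
The Fourier series converge rapidly because profiles are smooth in $\theta$. If the $g_k$ with $k\neq0$ are supported in $\mathcal C$, then so are the corresponding $f_k$.

### Solving the linearized equation

Call $(A,\sigma,\varepsilon)$ *generic* if
$$A-\tfrac\varepsilon2\notin\mathbb Z,\qquad2A-\sigma\notin(\mathcal I+2\mathbb Z)\cup\big(q-\tfrac d2+\mathbb Z\big).$$
For fixed $\sigma$ and $\varepsilon$, this excludes only countably many $A$.

**Proposition 4.1.** *Let $(A,\sigma,\varepsilon)$ be generic, with $\sigma<\frac{d-2}2$ and $0\le\varepsilon\le1$. Let $g\in\mathcal A_q^{A-1,\sigma}$. Assume one of the following:*

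*(a) $\sigma-\varepsilon>m+\alpha$;*

*(b) $\sigma=m$, $\varepsilon=0$, and the profile of $g$ contains no spherical harmonics of degree $0$ or $1$.*

*Then $\mathcal L_Rf=g$ has a solution $f\in\mathcal A_{q+1}^{A-\varepsilon/2,\,\sigma-\varepsilon}$.*

*Proof.* Put $A'=A-\varepsilon/2$, $\sigma'=\sigma-\varepsilon$ and $\eta=2A-\sigma=2A'-\sigma'$. All the operations below preserve the absence of harmonics of degree $0$ and $1$.

**Step 1: reduction to a source that is flat at $t=0$.** Let $\mathcal W^{\eta,j}$ consist of the profiles supported in $y\ge1$, with $\partial_\theta f$ supported in $\mathcal C$, such that
$$f=\mathcal O(r^\eta\tau^j),\qquad\partial_\theta f=\mathcal O(r^\eta\tau^{j+q}).$$
On $y\ge1$ we have $h\approx r^2$ and $\tau\approx t/r^2$.

Let $G\in\mathcal W^{\eta-2,j}$, where $j\ge0$ is an integer. The integrand for the mode $k=1$ in (4.3) is bounded by a multiple of $\xi^{d/2+\eta-2-j-q}$. By genericity this exponent is not $-1$. So one of the two choices of integral converges, and we use that one. Then (4.3) and (4.4) give
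$$\tilde\chi(y)\mathcal KG\in\mathcal W^{\eta,j+1},\qquad\mathcal L_R\big(\tilde\chi(y)\mathcal KG\big)-G\in\mathcal W^{\eta-2,j+1}.$$
Here we used that $F'(R)=\mathcal O(r^{-2})$, and that the cutoff errors are supported where $\tau\approx1$.

Start from $G=\tilde\chi(y)g$, iterate, and take a Borel sum in $\tau$. By (4.2), $\mathcal L_R$ loses at most two powers of $\tau$. We obtain $f^{(1)}\in\mathcal W^{\eta,1}\subset\mathcal A_{q+1}^{A',\sigma'}$ such that $g-\mathcal L_Rf^{(1)}$ has a profile that is $\mathcal O(h^{A-1}r^{-\sigma}\tau^N)$ for all $N$.

Differentiating the phase $r^2/4t$ costs only powers of $\tau$. We may therefore assume that the function $g$ itself satisfies
$$|\partial_t^j\nabla^kg|\lesssim h^{A-1-j}r^{-\sigma-k}\tau^N\qquad\text{for all }j,k,N.\tag{4.5}$$
It suffices to find a solution with
$$|\partial_t^j\nabla^kf|\lesssim h^{A'-j}r^{-\sigma'-k}.\tag{4.6}$$

**Step 2: a source supported in $\frac12\le t\le2$.** We claim that in this case there is a solution that vanishes for $t\ge2$ and satisfies
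$$|\partial_t^j\nabla^kf|\lesssim r^{-\sigma'-k}\langle r\rangle^{-N}\qquad(0\le t\le2),\tag{4.7}$$
with constants depending only on those in (4.5).

Replace $F'(R)$ by $F'(Q_\delta)$ and $g$ by $\tilde\chi(r/\delta)g$, and solve backward from zero data at $t=2$. The solution is smooth in time with Schwartz values. Since $\sigma<\frac{d-2}2$, all time derivatives of the source are bounded in polynomially weighted $H^1$ spaces, uniformly in $\delta$.

Lemma 2.1 applies uniformly in $\delta$, with $X=\{0\}$ and $M=0$. It bounds every $f_j=\partial_t^jf$ in $H^1$.

Let $w_N$ be a smooth positive radial weight equal to $1$ for $r\le2$ and to $r^N$ for $r\ge3$. The equation and interior elliptic estimates on unit balls give
$$\|[\Delta,w_N]f_j\|_{H^1}\lesssim1+\|w_{N-1}f_j\|_2+\|w_{N-1}f_{j+1}\|_2.$$
Lemma 2.1 and induction on $N$ now bound every $w_Nf_j$ in $H^1$. A weak limit as $\delta\to0$ obeys the same bounds and satisfies, for $x\neq0$,
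$$L_Rf_j=\partial_t^jg-if_{j+1}.\tag{4.8}$$

Apply interior elliptic estimates to (4.8), simultaneously for all $j$. On $r\ge1$ this gives (4.7). On an annulus $r\approx\rho\le1$, Hardy's inequality bounds the $L^2$ norm of $f_j$ by $C\rho$. The rescaled elliptic estimates then give $f_j\in\mathrm{Sym}^{-(d-2)/2}$ on $r\le1$.

Now suppose that all $f_j\in\mathrm{Sym}^{\eta_1}$ on $r\le1$, where $-\frac{d-2}2\le\eta_1<-\sigma'$. Put $\eta_2=\min(\eta_1+1,-\sigma')$. The right side of (4.8) lies in $\mathrm{Sym}^{\eta_2-2}$. In both cases (a) and (b), (3.2) and Lemma 3.1(b) give $f_j\in\mathrm{Sym}^{\eta_2}$. Finitely many such steps prove (4.7).

**Step 3: the case $A'<0$.** Decompose $g$ by a dyadic partition of unity into pieces supported in $\frac12T\le t\le2T$, with $T\in2^{\mathbb Z}$. Rescaling Step 2 gives solutions $f_T$ that vanish for $t\ge2T$ and satisfy
$$|\partial_t^j\nabla^kf_T|\lesssim T^{A'-j}r^{-\sigma'-k}\langle r/\sqrt T\rangle^{-N}.$$
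Since $A'<0$, the sum over $T\ge t/2$ converges and satisfies (4.6).

**Step 4: the case $A'>0$.** We use induction on $\lceil A'\rceil$. The function $\partial_tg$ satisfies (4.5) with $A-1$ in place of $A$. Hence $\mathcal L_R\tilde f=\partial_tg$ has a solution that satisfies (4.6) with $A'-1$ in place of $A'$.

In particular, $\tilde f$ extends smoothly to $t=0$ for $x\ne0$, and $\tilde f(0,\cdot)\in\mathrm{Sym}^{\eta-2}$. By Lemma 3.1(a), there is $\phi\in\mathrm{Sym}^\eta$ with $L_R\phi=-i\tilde f(0,\cdot)$. Put
$$f=\phi+\int_0^t\tilde f\,dt'.$$
Since $g(0,\cdot)=0$, we have $\mathcal L_Rf=g$. The bound (4.6) follows from $r^{2A'}\le h^{A'}$ and $\int_0^t(t'+r^2)^{A'-1}dt'\le h^{A'}/A'$. ∎

## 5. One bubble, to infinite order

For $h\le1$, define
$$\Theta_a=\frac{r_\mu^2}h\Big(\frac{h^\gamma}{r_\mu}\Big)^a=h^{\nu a}\Big(\frac{r_\mu}{\sqrt h}\Big)^{2-a}.$$
Up to constants, $\Theta_a$ decreases with $a$. For $a\ge2$ we have $h^{\nu a}\lesssim\Theta_a\lesssim h^{2\nu}$ and $\Theta_a^2\lesssim\Theta_{2a}$.

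By (1.3), the leading tail of $Q_\mu-R$ is $-bt^\ell r^{-m-\alpha}$. We first complete this tail to a solution of the linearized equation that oscillates only in $\mathcal C$.

**Lemma 5.1.** *Let $2<a'<\alpha$. There is a function $H$ on $\{t>0,\ r>0,\ h<1\}$ such that*
$$\mathcal L_R\big(H-bt^\ell r^{-m-\alpha}\big)=0.$$
*On $r\ge\mu$, it satisfies (4.1) with $h^Ar^{-\sigma}$ replaced by $r^{-m}\Theta_{a'}$.*

*Proof.* **Integer $\ell$.** Put $H_0=-br^{-m-\alpha}$, so that $L_RH_0=0$. Solve the Euler equations
$$L_RH_k=-i(\ell-k+1)H_{k-1},\qquad1\le k\le\ell,$$
with $H_k$ equal to $r^{2k-m-\alpha}$ times a polynomial in $\log r$. In view of $\mathcal I_0$, this polynomial is constant when $2k<\alpha$.

Put $H=\sum_{k=1}^\ell t^{\ell-k}H_k$. The terms with $2k<\alpha$ are $\mathcal O(r^{-m}\Theta_\alpha)$ on $r\ge\mu$. The other terms are $\mathcal O(r^{-m}h^{\nu\alpha}\langle\log h\rangle^C)$ there. Both bounds are $\lesssim r^{-m}\Theta_{a'}$.

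**Noninteger $\ell$: a radial solution.** Put $s_0=\ell-\frac{m+\alpha}2$, so that $2s_0=2\nu\alpha-m$ and $q=\frac d2+2s_0$. The equation $\mathcal L_R(t^{s_0}v(y))=0$ is the real-linear ODE
$$v''+\frac{d-1}yv'+F'(R(y))v+i\Big(s_0v-\frac y2v'\Big)=0.\tag{5.1}$$
The origin is a regular singular point. Frobenius' method gives a solution
$$v=-by^{-m-\alpha}+\mathcal O(y^{2-m-\alpha})\qquad(y\le1).$$
Logarithms can occur only from the order $y^{-m}$ onward, so they are covered by the remainder, as $\alpha>2$.

We claim that on $y\ge1$ every solution of (5.1) is a sum of two solutions,
$$v=v^0+v^{\rm osc},\qquad v^0=\mathcal O(y^{2s_0}),\qquad v^{\rm osc}=e^{i\theta}v^++e^{-i\theta}v^-,\qquad v^\pm=\mathcal O(y^{-d-2s_0}),\tag{5.2}$$
where $\theta=y^2/4$ and $v^0,v^\pm$ do not depend on $\theta$.

By (4.2), the operator in (5.1) multiplies $y^\eta e^{ik\theta}$ by
$$(k-k^2)\frac{y^2}4+i\Big(s_0-\frac\eta2+k\big(\eta+\tfrac d2\big)\Big),$$
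up to multiples of $y^{\eta-2}e^{\pm ik\theta}$. For $k=0$ this factor vanishes only at $\eta=2s_0$. For $k=1$ it vanishes only at $\eta=-d-2s_0$. For $k=-1$ its leading part is $-y^2/2$.

Thus, for each $z\in\mathbb C$, recursion gives two formal solutions in descending powers of $y$. One has leading term $zy^{2s_0}$ and only the mode $0$. The other has leading term $zy^{-d-2s_0}e^{i\theta}$ and only the modes $\pm1$. Their Borel sums solve (5.1) up to rapidly decreasing errors.

To remove these errors, put $Y=(v/y,\ v'-2s_0v/y)$. Then (5.1) takes the form
$$Y'=\big(0,\tfrac i2yY_2\big)+y^{-1}BY,$$
with $B$ constant and real-linear. The first term is skew-symmetric, so the propagator grows at most polynomially in both directions. Integrating from infinity therefore removes a rapidly decreasing error by a correction that decreases rapidly, with all its derivatives.

Taking $z=1$ and $z=i$ gives four solutions that are independent over $\mathbb R$. They span the solution space, which proves (5.2).

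**Noninteger $\ell$: confining the wave.** The functions $1,\hat x_1,\dots,\hat x_d$ are linearly independent on any open subset of $\mathbb S^{d-1}$. Hence there is a smooth real function $\Phi$ on the sphere that is supported in $\mathcal C$, has mean $1$, and is orthogonal to the harmonics of degree $1$. Put
$$W=\tilde\chi(y)t^{s_0}v^{\rm osc},\qquad G=(\Phi(x/r)-1)W.$$
The profile of $W$ is $\mathcal O(r^{2s_0}\tau^q)$. In the decomposition
$$t^{s_0}v+G=(t^{s_0}v-W)+\Phi W,$$
the first term does not oscillate and the second is supported in $\mathcal C$. So $t^{s_0}v+G+bt^\ell r^{-m-\alpha}$ satisfies (4.1) with weight $r^{-m}\Theta_\alpha$ on $r\ge\mu$.

The error is
$$\mathcal L_RG=r^{-2}(\Delta_{\mathbb S^{d-1}}\Phi)W+(\Phi-1)[\mathcal L_R,\tilde\chi(y)]\,t^{s_0}v^{\rm osc}.$$
The first term is supported in $\mathcal C$. The second is supported in $1\le y\le2$, and we represent it by a profile independent of $\theta$. Neither term contains harmonics of degree $0$ or $1$, and both belong to $\mathcal A_q^{\nu\alpha-1,m}$.

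Choose $A\in(\nu a',\nu\alpha)$ with $(A,m,0)$ generic. Proposition 4.1(b) gives $G_1\in\mathcal A_{q+1}^{A,m}$ with $\mathcal L_RG_1=\chi(h)\mathcal L_RG$. Since $h^A\lesssim\Theta_{a'}$, we can take
$$H=t^{s_0}v+G-G_1+bt^\ell r^{-m-\alpha}.\qquad∎$$

**Proposition 5.2.** *There are $h_0>0$ and a smooth function $U$ on $\{t>0,\ h<h_0\}$ such that*
$$U-Q_\mu\in\mathcal B_q^{\omega\nu,\,m},\qquad P(U)\in\mathcal B_q^{A,0}\quad\text{for every }A.$$
*Its profile satisfies $|U-Q_\mu|\le\frac12Q_\mu$.*

*Proof.* Since $\omega<\min(\alpha,\beta-\alpha)$, we can choose $\sigma\in(m+\alpha,\frac{d-2}2)$ such that
$$a:=\sigma-m+\omega<\min(2\alpha,\beta).$$
Choose $0<\varepsilon<\min(1,\omega,\sigma-m-\alpha)$, and put $A_0=\omega\nu+\gamma(\sigma-m)$. As a function of $\sigma$, $2A_0-\sigma$ equals $2\nu\sigma$ plus a constant. So we can arrange that $(A_0,\sigma,\varepsilon)$ is generic.

Since $h^\gamma\lesssim r_\mu$, we have $\mathcal B_q^{A_0,\sigma}\subset\mathcal B_q^{\omega\nu,m}$. Write $\mathcal L_\mu=i\partial_t+\Delta+F'(Q_\mu)$ and $\tilde\chi_\mu=\tilde\chi(r/\mu)$. By (1.3),
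$$F'(Q_\mu)-F'(R)=\mathcal O\big(r^{-2}(\mu/r)^\alpha\big)\qquad(r\ge\mu).\tag{5.3}$$

**Step 1: the first approximation.** Take $a'\in(2,\alpha)$ with $2a'\ge a$. Let $H$ be given by Lemma 5.1, and put $U_0=Q_\mu+\tilde\chi_\mu H$. Since $\Theta_{a'}\lesssim h^{2\nu}$, we have $U_0-Q_\mu\in\mathcal B_q^{2\nu,m}$.

Recall that $Q_\mu\approx r_\mu^{-m}$. Fix $h_0<1$ so small that $|U_0-Q_\mu|\le\frac14Q_\mu$ and $2\mu\le\sqrt t$ on $h<h_0$. Using $\mathcal L_RH=ib\ell t^{\ell-1}r^{-m-\alpha}$, we get
$$\begin{aligned}P(U_0)={}&i\big(\partial_tQ_\mu+\tilde\chi_\mu b\ell t^{\ell-1}r^{-m-\alpha}\big)+[\mathcal L_R,\tilde\chi_\mu]H\\&+\big(F'(Q_\mu)-F'(R)\big)\tilde\chi_\mu H+\big(F(U_0)-F(Q_\mu)-F'(Q_\mu)\tilde\chi_\mu H\big).\end{aligned}$$
After division by $r_\mu^{-m-2}$, the four terms have the following sizes, in the sense of the $\mathcal B_q$ bounds.

* The first has size $t^{-1}r_\mu^2(\mu/r_\mu)^a\le\Theta_a$, by (1.3) and $\gamma a>1$.
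* The second is supported in $r\approx\mu$, where $\Theta_{a'}\approx\Theta_a$.
* The third has size $(\mu/r_\mu)^\alpha\Theta_{a'}\le\Theta_{\alpha+a'}\lesssim\Theta_a$.
* The fourth has size $\Theta_{a'}^2\lesssim\Theta_{2a'}\lesssim\Theta_a$.

Since $\omega\le2$,
$$\Theta_a\lesssim(r_\mu^2/h)^{\omega/2}(h^\gamma/r_\mu)^a=h^{A_0}r_\mu^{m-\sigma}.$$
Hence $P(U_0)\in\mathcal B_q^{A_0,\sigma+2}$.

**Step 2: an approximate inverse.** Let $(A,\sigma,\varepsilon)$ be generic and $g\in\mathcal B_q^{A,\sigma+2}$. We construct $f$ with
$$f\in\mathcal B_{q+1}^{A,\sigma},\qquad\mathcal L_\mu f-g\in\mathcal B_q^{A+\nu\varepsilon,\,\sigma+2}.\tag{5.4}$$
Multiplying $g$ by $\chi(4h/h_0)$ changes it by a term of every order in $h$. We do so, and extend $g$ by zero.

The function $\chi(2y)g$ does not oscillate. In the variable $x/\mu$, it is $t^A\mu^{-\sigma-2}$ times a symbol of order $-\sigma-2$, which is bounded together with all its $t\partial_t$ derivatives. Lemma 3.2 gives $\phi$ with
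$$(\Delta+F'(Q_\mu))\phi=\chi(2y)g,\qquad|(t\partial_t)^j\nabla^k\phi|\lesssim t^Ar_\mu^{-\sigma-k}.$$
Put $f_1=\chi(y)\phi$. The remaining error is
$$g_1:=g-\mathcal L_\mu f_1=\tilde\chi(2y)g-i\partial_tf_1-[\Delta,\chi(y)]\phi.$$
It has size $h^{A-1}r_\mu^{-\sigma}$, and so it belongs to $\mathcal A_q^{A-1,\sigma}$.

Proposition 4.1(a) gives $f_2\in\mathcal A_{q+1}^{A-\varepsilon/2,\sigma-\varepsilon}$ with $\mathcal L_Rf_2=g_1$. Put $f=f_1+\tilde\chi_\mu f_2$. Then $f\in\mathcal B_{q+1}^{A,\sigma}$, and
$$\mathcal L_\mu f-g=-\chi(r/\mu)g_1+[\mathcal L_R,\tilde\chi_\mu]f_2+\big(F'(Q_\mu)-F'(R)\big)\tilde\chi_\mu f_2.$$
After division by $h^Ar_\mu^{-\sigma-2}$, these three terms have sizes
$$\mu^2/t,\qquad(\mu/\sqrt t)^\varepsilon,\qquad(\mu/r)^\alpha(r/\sqrt h)^\varepsilon.$$
The last term is supported in $r\ge\mu$, so each size is $\lesssim h^{\nu\varepsilon}$. This proves (5.4).

**Step 3: iteration.** Choose generic exponents $A_{i+1}\in(A_i+\frac12\nu\varepsilon,\ A_i+\nu\varepsilon)$. Suppose that $U_i-Q_\mu\in\mathcal B_q^{\omega\nu,m}$ and $P(U_i)\in\mathcal B_q^{A_i,\sigma+2}$. Let $f^{i}$ be given by Step 2 with $g=-P(U_i)$. Put
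$$U_{i+1}=U_i+\chi_if^{i},\qquad\chi_i=\chi(h/\delta_i),$$
with $\delta_i$ so small that $|\chi_if^{i}|\le2^{-i-3}Q_\mu$. Then
$$\begin{aligned}P(U_{i+1})={}&\chi_i\big(P(U_i)+\mathcal L_\mu f^{i}\big)+(1-\chi_i)P(U_i)+[\mathcal L_\mu,\chi_i]f^{i}\\&+\big(F(U_{i+1})-F(U_i)-F'(Q_\mu)\chi_if^{i}\big).\end{aligned}$$

The first term gains $h^{\nu\varepsilon}$ by (5.4). The last term gains $h^{\omega\nu}$ by Taylor's formula, because $U_i/Q_\mu$ and $U_{i+1}/Q_\mu$ stay within $\frac12$ of $1$.

The commutator contains at most one derivative of $f^{i}$, which costs one power of $\tau$ in the oscillatory part. Since $f^{i}\in\mathcal B_{q+1}^{A_i,\sigma}$, the commutator is bounded in $\mathcal B_q^{A_i,\sigma+2}$ uniformly in $\delta_i$. It and the second term are supported in $h\ge\delta_i$, so they have every order.

Thus $P(U_{i+1})\in\mathcal B_q^{A_{i+1},\sigma+2}$.

Choose each $\delta_i$ small enough for Borel summation of both $\sum\chi_if^{i}$ and $\sum\mathcal L_\mu(\chi_if^{i})$. The limit $U$ then satisfies $P(U)-P(U_i)\in\mathcal B_q^{A_i,\sigma+2}$ for every $i$. Since $A_i\to\infty$ and $r_\mu\gtrsim h^\gamma$, the proposition follows. ∎

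## 6. Gluing the bubbles

Choose a point $x_0\notin X$ that lies on no line through two points of $X$. The directions of the vectors $x_j-x_0$ are then distinct. Take narrow closed circular cones $\mathcal C^{(j)}$ around these directions, meeting one another only at $0$.

The cones $\mathcal C_j=x_j+\mathcal C^{(j)}$ are contained in $(x_0+\mathcal C^{(j)})\setminus\{x_0\}$. They are therefore **pairwise disjoint**.

Apply Proposition 5.2 with $\gamma=\gamma_j$ and $\mathcal C=\mathcal C^{(j)}$. The scaling $U\mapsto\Lambda^mU(\Lambda^2t,\Lambda x)$ preserves the cone and the phase $r^2/4t$, and it replaces $\mu$ by $\Lambda^{2\nu_j}\mu$. After scaling, translating and multiplying by $e^{i\varphi_j}$, we obtain an approximate solution $U_j$ close to $Q_j$. It is defined for small $t$ and small $r_j=|x-x_j|$. Write $q_j=s_c+2\alpha\nu_j$.

On compact sets where $r_j>0$, the function $\Delta U_j$ is bounded as $t\to0$, because $q_j>2$. By the equation, $\partial_tU_j$ is bounded there too. Hence $U_j(t)$ converges locally uniformly to a function $u_j^*$.

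The $\theta$-mean of the profile of $U_j$ has the same limit. It follows that $u_j^*$ is smooth on a punctured ball, and
$$\big|\nabla^k\big(u_j^*-e^{i\varphi_j}R(\cdot-x_j)\big)\big|\lesssim r_j^{2\omega\nu_j-m-k}.$$

**Definition 6.1.** A function $u^*\in C^\infty(\mathbb R^d\setminus X)$ is *admissible* if it equals $u_j^*$ near each $x_j$, and $|\nabla^ku^*|\lesssim|x|^{-n-k}$ for large $|x|$ and all $k$. If $p$ is not an odd integer, we also require $|u^*|\gtrsim\langle x\rangle^{-n}$ everywhere.

Admissible functions exist. Near $x_j$ the function $u_j^*$ has a smooth logarithm. Patch these logarithms with $-n\log\langle x\rangle$ by a partition of unity, and exponentiate.

**Proposition 6.2.** *For every admissible $u^*$, there is a function $\Psi$ that satisfies (H1)–(H3) and has the form (6.2) below.*

*Proof.* Let $\chi_j$ be cutoffs with small disjoint supports, equal to $1$ near $x_j$ and supported where $u^*=u_j^*$. For $0<t\le T_0$, with $T_0$ small, put
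$$\Psi_0=u^*+\sum_j\chi_j(U_j-u^*).$$
Near $x_j$ this equals $U_j$. If $p$ is not an odd integer, then $|\Psi_0|\gtrsim\langle x\rangle^{-n}$.

We now use profiles whose $\theta$-derivative is supported in the union of the cones $\mathcal C_j$ with $j$ not quantized. On $\mathcal C_j$ we substitute $\theta=r_j^2/4t$. Because the cones are disjoint, this is well defined and compatible with products.

Put $\lambda=t\langle x\rangle^{-1/2}$. Let $\mathcal Z^B$ be the class of such profiles that satisfy
$$|Zf|\lesssim D^N\lambda^B\langle x\rangle^{-n},\qquad|Z\partial_\theta f|\lesssim D^N\lambda^B\,t^S\langle x\rangle^{-S-d/2}\tag{6.1}$$
for all $N$ and all $Z=(t\partial_t)^j\langle x\rangle^k\nabla_x^k\partial_\theta^l$. If $S=\infty$, there is no dependence on $\theta$ and the second condition is omitted.

*The initial error.* Put $\mathcal R=\sum_j\chi(r_j/\sqrt t)P(U_j)$. It is compactly supported in $x$ and is $O(t^\infty)$ with all derivatives. We claim that
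$$P(\Psi_0)-\mathcal R\in t^{-1}\mathcal Z^{B_0},\qquad B_0=\min\big(\{1\}\cup\{q_j-S:j\text{ not quantized}\}\big)>0.$$

Near $x_j$ this follows from Proposition 5.2, since $t+r_j^2\approx r_j^2$ where $r_j\ge\sqrt t$.

Where $\chi_j$ varies, the error is
$$\chi_jP(U_j)+(1-\chi_j)\Delta u^*+[\Delta,\chi_j](U_j-u^*)+F(\Psi_0)-\chi_jF(U_j).$$
Its profile is bounded, and its $\theta$-derivative is $O(t^{q_j-1})$. The same holds after applying any $Z$.

Elsewhere the error is $\Delta u^*+F(u^*)$. This is a symbol of order $-n-2$, because $n(p-1)>2$. The claim follows.

*Improving the error.* Let $g\in t^{-1}\mathcal Z^B$ with $B>0$. Define $f=\mathcal Kg$ by (4.3). For the nonzero modes on $\mathcal C_j$, use $x_j$ as the origin, and always use $\int_0^1$.

We have $f\in\mathcal Z^B$. For the mode $0$ this follows from $B>0$. For the mode $1$, use $\langle\xi x\rangle\ge\xi\langle x\rangle$. The required bound then reduces to
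$$\int_0^1\xi^{d/2-1}\,\xi^{S+B}\,\xi^{-S-d/2-B/2}\,d\xi<\infty.$$
The other modes gain a factor $t\langle x\rangle^{-2}\le\lambda$. Division by $r_j^2$ is harmless, because $g$ vanishes to infinite order at $x_j$.

By (4.4),
$$(i\partial_t+\Delta)f-g\in\langle x\rangle^{-2}\mathcal Z^B\subset t^{-1}\mathcal Z^{B+1}.$$

Next let $\Psi'\in\Psi_0+\mathcal Z^{B_0}$ and $f\in\mathcal Z^B$. If $p$ is not an odd integer, assume that both $\Psi'$ and $\Psi'+f$ are within $\frac12|\Psi_0|$ of $\Psi_0$. The chain rule gives
$$F(\Psi'+f)-F(\Psi')\in\langle x\rangle^{-n(p-1)}\mathcal Z^B\subset t^{-1}\mathcal Z^{B+1}.$$
Indeed, near $X$ the derivatives of the profile of $\Psi'$ lose only powers of $D$, which (6.1) absorbs. Also, a $\theta$-derivative falls either on $f$ or on $\Psi'$, and in both cases it produces the second weight in (6.1).

*Iteration.* Define
$$\Psi_{i+1}=\Psi_i-\chi(\lambda/\delta_i)\,\mathcal K\big(P(\Psi_i)-\mathcal R\big).$$
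Choose the $\delta_i$ small enough for Borel summation and, when it is required, for the closeness to $\Psi_0$ assumed above. The cutoffs change the corrections by terms of every order. Moreover, by (4.2), $i\partial_t+\Delta$ maps $\mathcal Z^B$ into $t^{-1}\mathcal Z^{B-4}$.

It follows that $P(\Psi_i)-\mathcal R\in t^{-1}\mathcal Z^{B_0+i}$. The limit satisfies
$$\Psi\in\Psi_0+\mathcal Z^{B_0},\qquad P(\Psi)-\mathcal R\in\bigcap_B\mathcal Z^B.\tag{6.2}$$
This gives (H3).

*Verification of (H1).* On bounded sets, derivatives of $\Psi$ cost only powers of $t$. At infinity, each spatial derivative of the oscillatory part costs at most $\langle x\rangle/t$. That part has size $t^S\langle x\rangle^{-S-d/2}$, and $S+\frac d2\ge n+2$. This gives the upper bounds. The lower bound holds by construction.

*Verification of (H2).* As $(t,x)\to(0,x_j)$,
$$|\Psi|=(1+o(1))|Q_j|\le(1+o(1))\,c\,r_j^{-m}.$$
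Away from $X$, $\Psi$ is bounded. The first bound in (2.1) now follows from (1.2).

Since $q_j>2$ and $S>2$, we have $|\partial_t\Psi|\lesssim t^{-1}(\mu_j+r_j)^{-m}$ near $x_j$, and $|\partial_t\Psi|\lesssim t^{-1}\langle x\rangle^{-n}$ away from $X$. Hence
$$|\partial_tF'(\Psi)|\lesssim|\Psi|^{p-2}|\partial_t\Psi|\lesssim t^{-1}D^{-2}.\qquad∎$$

## 7. Proof of Theorem 1.1 and Corollary 1.2

Let $u=\Psi+f$ be given by Propositions 6.2 and 2.2. Statement (1) follows from Proposition 5.2 and (6.2). Also, $u(t)\to u^*$ locally uniformly on $\mathbb R^d\setminus X$.

**Dyadic bounds.** Let $0\le s<S$. Split each profile into its $\theta$-mean and its oscillatory part, and localize to dyadic annuli of radius $\rho$. Interpolation between integer Sobolev norms gives two bounds.

* A nonoscillatory piece of amplitude $M$ has $\dot H^s$ norm $\lesssim M\rho^{d/2-s}$.
* An oscillatory piece with $\rho\gtrsim\sqrt t$ and amplitude $M(t/\rho^2)^S$ loses a factor $\rho/t$ for each derivative. Its $\dot H^s$ norm is therefore $\lesssim M\rho^{d/2-s}(t/\rho^2)^{S-s}$.

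Elements of $\mathcal Z^{B_0}$ are $O(t^\infty)$, with all derivatives, on $r_j\lesssim\sqrt t$. The remainder $f$ is $O(t^\infty)$ in the Schwartz space.

Consequently, for $\mu_j\lesssim\rho\lesssim1$, the piece of $\chi_j(u-Q_j)$ at $r_j\approx\rho$ has $\dot H^s$ norm
$$\lesssim(t+\rho^2)^{\omega\nu_j}\rho^{s_c-s}.\tag{7.1}$$
The central piece, where $r_j\lesssim\mu_j$, obeys the same bound with $\rho=\mu_j$. The corresponding pieces of $Q_j$ have norm $\lesssim\rho^{s_c-s}$.

For large $\rho$, (6.1) shows that the piece of $u$ at $|x|\approx\rho$ has norm $\lesssim\rho^{-1/2-s}+(t/\rho)^{S-s}$. The second term is absent if $S=\infty$. These bounds are summable over dyadic $\rho$. Hence $u\in C((0,T];H^s)$, and $(1-\sum\chi_j)u$ is uniformly bounded in $H^s$.

Finally, each fixed annular piece converges in $H^s$ as $t\to0$. This follows by interpolating uniform convergence with the bound for a larger exponent below $S$.

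**Proof of (2).** For $s<s_c$, the bounds $\rho^{s_c-s}$ are summable over dyadic $\rho\le1$, and the central pieces tend to zero. Dominated convergence gives $u(t)\to u^*$ in $H^s$.

**Proof of (4).** Write
$$\zeta=\sum_j\chi_j(u-Q_j)+\Big(1-\sum_j\chi_j\Big)u-\sum_j(1-\chi_j)Q_j.$$
The functions $(1-\chi_j)Q_j$ are symbols of order $-m$, uniformly in $t$. So the last two terms are bounded and convergent in $\dot H^s$ for $s_c<s<S$.

Summing (7.1) separately over $\rho\le\sqrt t$ and $\rho\ge\sqrt t$ gives
$$\|\chi_j(u-Q_j)\|_{\dot H^s}\lesssim t^{\omega\nu_j}\mu_j^{s_c-s}+1+|\log t|\,t^{\omega\nu_j-(s-s_c)/2}.$$
The first term absorbs the third, because $\gamma_j>\frac12$. This proves the stated bound.

For $\mu_j\lesssim\rho\lesssim1$ we have $t+\rho^2\lesssim\rho^{1/\gamma_j}$. Thus (7.1) is $\lesssim\rho^{s_c-s+\omega\nu_j/\gamma_j}$. When these exponents are positive, dominated convergence gives the stated limit.

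**Proof of (3).** By (7.1), $u-\sum_j\chi_jQ_j$ is bounded in $\dot H^{s_c}$. Put $G_j=(e^{\mu_j^2\Delta}-e^\Delta)R$. After translating $x_j$ to the origin,
$$\chi_jQ_{\mu_j}-G_j=\big(Q_{\mu_j}-e^{\mu_j^2\Delta}R\big)-\big((1-\chi_j)Q_{\mu_j}-e^\Delta R\big).$$
The first bracket is a critical rescaling of $Q-e^\Delta R$. Since $\alpha>2$, this function and the second bracket are smooth symbols of order $-m-2$, uniformly in $t$. Both brackets are therefore bounded in $\dot H^{s_c}$. It remains to compute the norm of $\sum_je^{i\varphi_j}G_j(\cdot-x_j)$.

With the unitary Fourier transform,
$$\widehat{G_j}(\xi)=c_*|\xi|^{m-d}\big(e^{-\mu_j^2|\xi|^2}-e^{-|\xi|^2}\big).$$
Hence
$$\|G_j\|_{\dot H^{s_c}}^2=c_*^2\,|\mathbb S^{d-1}|\,\gamma_j|\log t|+O(1).$$
For $i\ne j$, the decay of the Fourier transform of surface measure on the sphere bounds the cross term by
$$C\int_0^\infty\min(1,\rho^2)\,\big\langle\rho|x_i-x_j|\big\rangle^{-(d-1)/2}\,\frac{d\rho}\rho<\infty.$$
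This proves (3) and completes the proof of Theorem 1.1. ∎

**Proof of Corollary 1.2.** Let $\phi\in C_c^\infty(\mathbb R^d)$. For small $\delta$, the function
$$u^*=\bar\phi+\sum_j\chi(r_j/\delta)(u_j^*-\bar\phi)$$
is admissible, and $\|u^*-\bar\phi\|_{H^s}\lesssim\delta^{s_c-s}$. Let $u$ be the corresponding solution.

The function $\bar u(t_0-t)$ solves (1.1), has initial datum $\bar u(t_0)\in H^\infty$, and blows up at time $t_0$ with the prescribed points and rates. By statement (2), its initial datum is arbitrarily close to $\phi$ in $H^s$ if we take first $\delta$ and then $t_0$ small. ∎
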